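\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bi}{\mathbf i}
\newcommand{\tS}{\widetilde S}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\RR}{\mathsf R}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[Double covers of symmetric groups at the prime $2$]
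{The double covers of symmetric groups at the prime $2$ and odd
quiver Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the group algebra of either Schur double cover of
$S_n$, over the $2$-adic integers with a cube root of unity
adjoined, is a deformed cyclotomic quiver Hecke algebra of type
$A_1^{(1)}$ with two odd vertices, in which the central involution
plays the role of the sign. We deduce that $2$-blocks of the same
weight are splendidly Rickard equivalent, for the double covers of
the symmetric and of the alternating groups. We also construct a
flat graded family joining the spin group algebra in
characteristic $0$ to the symmetric group algebra in
characteristic $2$, and use it to factor the $2$-modular spin
decomposition matrices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Tysse and Wang \cite{TW} carried the theory of Farahat and Higman
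\cite{FH} over to Schur's double covers $\tS_n$ of the symmetric
groups \cite{Sch}. They showed that Catalan numbers govern the
squares of the odd Jucys--Murphy elements, and they noticed the
same numbers in a congruence of Murray for $\F_2S_n$. This led
them to ask for a conceptual link between spin representations in
characteristic $0$ and representations of $S_n$ in characteristic
$2$ \cite[\S1.3]{TW}. There is an obvious link between the rings:
the central involution $z\in\tS_n$ acts by $1$ on linear
representations and by $-1$ on spin representations, and these
values agree modulo $2$. The real issue is which part of the
structure of $\F_2S_n$ lifts to the spin side.

Two theorems are central to the structure of $\F_pS_n$. It is a
cyclotomic quiver Hecke algebra of type $A_{p-1}^{(1)}$, by
Brundan--Kleshchev \cite{BK1} and Rouquier \cite{Ro2}, and blocks
of equal weight are derived equivalent, by Chuang--Rouquier
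\cite{CR}. For odd $p$ both theorems have spin versions. The first
is due to Kang--Kashiwara--Tsuchioka \cite{KKT}. The second, which
was predicted by Kessar--Schaps \cite{KS}, is due to
Brundan--Kleshchev \cite{BK2} and Ebert--Lauda--Vera \cite{ELV}.
These results on $\tS_n$ require $2$ to be invertible. The prime
$2$ is the only one at which the group algebra of $\tS_n$ does not
split into a linear part and a spin part, and to our knowledge
neither theorem was available there.

\subsection{}
In this paper we prove both theorems for $\tS_n$ at the prime $2$.
Let $\OO=\Z_2[\omega]$, where $\omega$ is a primitive cube root of
unity.

Our first result (Theorem~\ref{th:iso}) is a quiver Hecke
presentation of the whole group algebra $\OO\tS_n$. It has type
$A_1^{(1)}$, and its generators commute up to powers of $z$. At
$z=1$ it is a presentation of $\OO S_n$. At $z=-1$ it presents the
spin group algebra as a deformed cyclotomic quiver Hecke
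superalgebra with {\em two odd vertices}. This is our answer to
the question of Tysse and Wang. A vertex can be declared odd only
if its row in the Cartan matrix is even, and among the types
$A^{(1)}_{p-1}$ this happens just for $p=2$. So the quiver Hecke
structure of $\F_2S_n$ has an even and an odd lift to
characteristic $0$. The linear and the spin representations belong
to these two lifts, and $\OO\tS_n$ glues them together.

The polynomial generators $y_a$ are obtained from the odd
Jucys--Murphy elements $M_a$ by solving
$$
M_a=\frac{y_a(1+\ep y_a^2)}{1+y_a^4},
$$
where $\ep\in\{1,z\}$ is the square of a lift of a transposition.
The main difficulty is to normalize the intertwiners $2$-adically,
for both values of $z$ at once. Square roots are not available for
this purpose, and we use the generating function of the Catalan
numbers in their place.

Our second result (Theorem~\ref{th:derived}) says that every block
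of $\OO\tS_n$ of weight $w$ is splendidly Rickard equivalent to
the principal block of $\OO\tS_{2w}$. The equivalences descend to
the spin group algebras, and to the alternating groups and their
double covers. In particular, the $2$-adic block components of the
even centers studied in \cite{TW} depend only on the weight.
Unlike the theorem of Chuang and Rouquier, this one is false over
$\Z_2$: the root of unity $\omega$ is needed
(Remark~\ref{rem:omega}).

The presentation of $\OO\tS_n$ is not homogeneous. Our third
result (Theorem~\ref{th:family}) is a homogeneous companion: a
graded algebra, free over $\OO[\hbar]$, whose fibers include the
spin group algebra in characteristic $0$ and the symmetric group
algebra in characteristic $2$. It yields a factorization of the
$2$-modular spin decomposition matrix through a graded algebra in
characteristic $0$, with a unitriangular adjustment matrix
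(Theorem~\ref{th:adjust}). We do not compute the two factors.

\subsection{}
Several ingredients come from earlier work. The $2$-blocks of spin
characters were studied by Benson \cite{Be} and determined by
Bessenrodt--Olsson \cite{BO}, whose residue pattern
$0,1,1,0,0,1,1,0,\ldots$ reappears in our idempotents. Fayers
\cite{Fa} and Fayers--McDowell \cite{FM} applied $i$-induction and
runner swapping operators to spin characters at $p=2$. The affine
algebra from which we start is due to Wang \cite{Wa} and
Khongsap--Wang \cite{KW}. The odd nilHecke relations are those of
\cite{EKL, KKT}, and the idea of treating the sign as a parameter
of square $1$ is familiar from the covering algebras of Hill--Wang
\cite{HW}. Rescaling intertwiners is the method of
\cite{BK1, Ro2, KKT}, and inhomogeneous integral presentations for
$S_n$ were given by Hu--Mathas \cite{HM}. Our complexes are
modeled on the Rickard complexes of \cite{CR}, and we prove that
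they are invertible by reduction to that paper.

\subsection{}
Section~\ref{sec:prelim} introduces the double covers and a
completed affine Hecke algebra. In Section~\ref{sec:inter} we
change variables and normalize the intertwiners, and in
Section~\ref{sec:iso} we prove the presentation. The derived
equivalences are constructed in Section~\ref{sec:derived}.
Section~\ref{sec:dec} treats the graded family and the
decomposition numbers.

\section{The preliminaries}
\label{sec:prelim}

\subsection{The group algebras of the double covers}
Let $k=\OO/2\OO=\F_4$. The ring $\Lambda=\OO[z]/(z^2-1)$ is local,
with maximal ideal $\mm=(2,z-1)$ and residue field $k$. For a
$\Lambda$-module $M$ put
$$
M^{\pm}=M/(z\mp1)M,\qquad \overline M=M/\mm M .
$$
If $M$ is a direct product of copies of $\Lambda$, then
\begin{equation}\label{eq:glue}
M=\{(m^+,m^-)\in M^+\times M^- \mid m^+\equiv m^- \bmod 2\}.
\end{equation}

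Fix $\ep\in\{1,z\}$. The group $\tS_n$ is generated by a central
involution $z$ and elements $t_1,\ldots,t_{n-1}$ with
\begin{equation}\label{eq:group}
t_a^2=\ep,\quad t_at_{a+1}t_a=t_{a+1}t_at_{a+1},\quad
t_at_b=zt_bt_a\quad(|a-b|>1).
\end{equation}
The two values of $\ep$ give the two double covers of Schur, and
$\ep=z$ is the choice in \cite{TW}. We write $s_a$ for the image
of $t_a$ in $S_n$, and we choose a lift $t_w$ of each $w\in S_n$.

The group algebra $A_n=\OO\tS_n$ is free over $\Lambda$ with basis
$\{t_w\}$. It is $\Z/2$-graded, with all $t_a$ odd. We have
$A_n^+=\OO S_n$ and $\overline{A}_n=kS_n$, while $A_n^-=\OO S_n^-$
is the spin group algebra. The Jucys--Murphy elements of $A_n$ are
defined by
$$
M_1=0,\qquad M_{a+1}=(1+zt_aM_a)t_a^{-1}.
$$
They specialize to the usual Jucys--Murphy elements at $z=1$ and
to the odd ones at $z=-1$.

\subsection{The completed affine Hecke algebra}
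\label{sec:affine}
Let $H_n$ be the $\Lambda$-algebra with odd generators
$t_1,\ldots,t_{n-1}$, $x_1,\ldots,x_n$, subject to
\eqref{eq:group} and
\begin{gather}
x_ax_b=zx_bx_a\quad(a\ne b),\qquad
t_ax_b=zx_bt_a\quad(b\ne a,a+1), \notag\\
x_{a+1}t_a-zt_ax_a=1=t_ax_{a+1}-zx_at_a. \label{eq:cross}
\end{gather}
The elements $x_1^{r_1}\cdots x_n^{r_n}t_w$ form a $\Lambda$-basis
of $H_n$, and $x_a\mapsto M_a$ induces an isomorphism
$H_n/(x_1)\cong A_n$. These facts are well known at $z=1$ and at
$z=-1$; see \cite[Chapters 3 and 13]{Kle} and \cite{Wa, KW}. They
follow over $\Lambda$ because the monomials clearly span and
$\Lambda$ embeds in $\OO\times\OO$. By \eqref{eq:cross}, the ring
$Z=\Lambda[x_1^2,\ldots,x_n^2]^{S_n}$ is central in $H_n$.

Let $I=\{0,1\}$. Each $\bi\in I^n$ defines a homomorphism $Z\to k$
by $x_a^2\mapsto i_a$. Let $\widehat Z$ be the completion of $Z$
at the intersection of their kernels, and put
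$\widehat H_n=\widehat Z\otimes_ZH_n$. This algebra contains
$$
F_n=\widehat Z\otimes_Z\Lambda[x_1^2,\ldots,x_n^2]
=\bigoplus_{\bi\in I^n}
\Lambda[[x_1^2-i_1,\ldots,x_n^2-i_n]]\,e(\bi),
$$
where the $e(\bi)$ are orthogonal idempotents with sum $1$, and
$F_n^{S_n}=\widehat Z$. Let $P_n$ be the subalgebra generated by
$F_n$ and the $x_a$. It is free of rank $2^n$ over its central
subring $F_n$, and
$$
\widehat H_n=\bigoplus_{w\in S_n}P_n\,t_w .
$$
The eigenvalues of the Jucys--Murphy elements on $kS_n$ lie in
$\F_2$. Hence completion does not change $A_n$, and
\begin{equation}\label{eq:cyc}
\widehat H_n/(x_1)=A_n .
\end{equation}
Elements of $\widehat H_n$ and their images in $A_n$ are denoted
by the same symbols. The $e(\bi)$ lift the usual weight
idempotents of $kS_n$.

Each $\overline P_ne(\bi)=k[[x_1-i_1,\ldots,x_n-i_n]]$ is a
domain. So \eqref{eq:glue} gives the following.

\begin{lemma}\label{lem:div}
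Let $a\ne b$. An element of $P_n$ is divisible by $x_b^2-x_a^2$ if
its images in $P_n^+$ and in $P_n^-$ are.
\end{lemma}

The central element $\prod_{a<b}(x_b^2-x_a^2)^2$ is not a zero
divisor in $\widehat H_n$. Fractions below are taken in the
localization at this element. Let $\sigma_a$ be the
$\widehat Z$-linear automorphism of $P_n$ with
$\sigma_a(x_b)=zx_{s_a(b)}$. It sends $e(\bi)$ to $e(s_a\bi)$.

\subsection{The blocks}
\label{sec:blocks}
For $\alpha=(\alpha_0,\alpha_1)$ with $\alpha_0+\alpha_1=n$, let
$e_\alpha$ be the sum of the $e(\bi)$ such that $\bi$ has
$\alpha_0$ entries equal to $0$. It is central. By the description
of the blocks of $kS_n$ \cite[Chapter 11]{Kle}, the blocks of
$A_n$ are the nonzero algebras $B_\alpha=A_ne_\alpha$. The weight
of $B_\alpha$ is
$$
w=\alpha_0-d^2,\qquad\text{where } d=\alpha_0-\alpha_1,
$$
and every pair $(d,w)\in\Z\times\Z_{\ge0}$ occurs for exactly one
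block of one $A_n$. Put $\la_0(\alpha)=1-2d$ and
$\la_1(\alpha)=2d$. The $i$th reflection adds $\la_i(\alpha)$ to
$\alpha_i$. The two reflections fix $w$ and send $d$ to $1-d$ and
$-d$. Thus the blocks of a given weight form a single orbit.

\section{The intertwiners and Catalan numbers}
\label{sec:inter}

\subsection{A change of variables}
Put $c_0=0$, $c_1=\omega$, and
$$
X(y)=\frac{y(1+\ep y^2)}{1+y^4},\qquad
\rho(v)=\frac{v(1+\ep v)^2}{(1+v^2)^2},
$$
so that $X(y)^2=\rho(y^2)$. Modulo $\mm$ we have
$\rho(v)=v/(1+v)^2$. Hence $\rho(c_i)\equiv i$ and $\rho'(c_i)$ is
a unit. By Hensel's lemma there is a unique $v_a\in F_n$ with
$\rho(v_a)=x_a^2$ which is congruent to $c_{i_a}$ modulo the
maximal ideal of each $F_ne(\bi)$. Define
$$
y_a=x_a\,\frac{1+v_a^2}{1+\ep v_a}.
$$
This is $x_a$ times a unit of $F_n$, and
$$
y_a^2=v_a,\quad x_a=X(y_a),\quad y_ay_b=zy_by_a\ \ (a\neq b),
\quad \sigma_a(y_b)=zy_{s_a(b)} .
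$$
Since $\rho'(c_i)$ is a unit, we also have
\begin{equation}\label{eq:Fy}
F_n=\bigoplus_{\bi\in I^n}
\Lambda[[y_1^2-c_{i_1},\ldots,y_n^2-c_{i_n}]]\,e(\bi).
\end{equation}

For $u=x$ or $u=y$, and $a\ne b$, we write
$$
\ell_{ab}(u)=u_b+zu_a,\qquad \Delta_{ab}(u)=u_b^2-u_a^2,\qquad
\beta_{ab}(u)=\frac{\ell_{ab}(u)}{\Delta_{ab}(u)} .
$$
The square $\ell_{ab}(u)^2=u_a^2+u_b^2+(1+z)u_au_b$ is central in
$P_n$. The ratio $\Delta_{ab}(x)/\Delta_{ab}(y)$ is a unit of
$F_n$, and $\Delta_{ab}(u)$ is itself a unit of $F_ne(\bi)$ when
$i_a\ne i_b$. Expanding the numerators gives
\begin{equation}\label{eq:beta}
u_b\beta_{ab}(u)-z\beta_{ab}(u)u_a=1=
\beta_{ab}(u)u_b-zu_a\beta_{ab}(u).
\end{equation}

\subsection{A braid identity}
Let $E_{ab}$ be the sum of the $e(\bi)$ with $i_a=i_b$. We call
$\Psi$ an {\em $a$-intertwiner} if $\Psi f=\sigma_a(f)\Psi$ for
all $f\in P_n$.

\begin{lemma}\label{lem:braid}
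Let either $\gamma_{ab}=\beta_{ab}(x)$ for all $a<b$, or
$\gamma_{ab}=E_{ab}\beta_{ab}(y)$ for all $a<b$. For each $a$ let
$\Psi_a$ be an $a$-intertwiner, and put
$T_a=\Psi_a+\gamma_{a,a+1}$. Then
$T_a^2=\Psi_a^2+\gamma_{a,a+1}^2$, and
\begin{multline*}
T_aT_{a+1}T_a-T_{a+1}T_aT_{a+1}\\
=\Psi_a\Psi_{a+1}\Psi_a-\Psi_{a+1}\Psi_a\Psi_{a+1}
+z\gamma_{a,a+2}\,(T_a^2-T_{a+1}^2).
\end{multline*}
\end{lemma}

\begin{proof}
To ease notation take $a=1$, and write $B=\gamma_{12}$,
$B'=\gamma_{23}$, $C=\gamma_{13}$. We have
$$
\sigma_1B=-B,\qquad \sigma_2B'=-B',\qquad
\sigma_1B'=\sigma_2B=zC.
$$
The formula for $T_a^2$ follows. Let $u$ be $x$ or $y$ as
appropriate, and put $S=u_1u_2+u_2u_3+zu_1u_3$. Then
$$
\ell_{12}\ell_{23}=S+zu_2^2,\quad
z\ell_{13}\ell_{12}=S+zu_1^2,\quad
z\ell_{23}\ell_{13}=S+zu_3^2 ,
$$
and
$\Delta_{13}(S+zu_2^2)=\Delta_{23}(S+zu_1^2)+\Delta_{12}(S+zu_3^2)$.
Any two of $E_{12},E_{23},E_{13}$ have the same product. Dividing
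by $\Delta_{12}\Delta_{23}\Delta_{13}$, we obtain the first of the
identities
$$
BB'=z(CB+B'C),\qquad B'B=z(BC+CB').
$$
The second follows by reversing all products. As $B'^2$ is central,
the first identity also gives
$$
BB'B=zCB^2+zB'CB,\qquad B'BB'=zCB'^2+zB'CB .
$$
Now expand both triple products and move the $\Psi$'s to the
right. The result is
$$
T_1T_2T_1=\Psi_1\Psi_2\Psi_1+zCT_1^2+W,\qquad
T_2T_1T_2=\Psi_2\Psi_1\Psi_2+zCT_2^2+W,
$$
where $W=B'\Psi_1\Psi_2+B\Psi_2\Psi_1+zB'C\Psi_1+zBC\Psi_2+zB'CB$.
\end{proof}

By \eqref{eq:cross} and \eqref{eq:beta}, the element
$\phi_a=t_a-\beta_{a,a+1}(x)$ is an $a$-intertwiner. Applying the
lemma with $T_a=t_a$, we get
\begin{equation}\label{eq:phi}
\phi_a^2=\ep-\beta_{a,a+1}(x)^2,\qquad
\phi_a\phi_{a+1}\phi_a=\phi_{a+1}\phi_a\phi_{a+1}.
\end{equation}

\subsection{The normalizing factor}
Let
$$
c(T)=\sum_{j\ge0}\frac1{j+1}\binom{2j}{j}T^j
$$
be the generating function of the Catalan numbers, so that
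$c-Tc^2=1$. Let $p,q,r$ lie in a complete commutative local ring,
with $r$ in the maximal ideal, and put
$$
\Gamma(p,q;r)=1+p(p-q)\,r\,c(pqr).
$$
The quadratic equation for $c$ gives
\begin{equation}\label{eq:catalan}
\Gamma(p,q;r)\,\Gamma(q,p;r)=1+(p-q)^2r .
\end{equation}

In the next proposition $n=2$, and we omit the subscripts from
$\ell_{12}$, $\Delta_{12}$, $\beta_{12}$ and $\sigma_1$.

\begin{proposition}\label{prop:g}
For each $i\in I$ there is an even central unit $g$ of $P_2e(i,i)$
such that
\begin{equation}\label{eq:g}
g\,\sigma(g)\big(\ep-\beta(x)^2\big)=-\beta(y)^2,\qquad
\beta(y)-g\,\beta(x)\in P_2e(i,i).
\end{equation}
\end{proposition}

\begin{proof}
We work in $P=P_2e(i,i)$ and look for $g$ in the form
$\Delta(x)/(h\,\Delta(y))$. It suffices to find an even central
unit $h$ with
\begin{align}
h\,\sigma(h)\,\ell(y)^2&=\ell(x)^2-\ep\Delta(x)^2,\label{eq:h1}\\
h\,\ell(y)&\equiv\ell(x) \pmod{\Delta(y)}.\label{eq:h2}
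\end{align}
We solve these conditions in $P^-$, then in $P^+$, and glue.

Let $z=-1$, so that $\ep=\pm1$. Put $p=\ep y_1^2$, $q=\ep y_2^2$,
and
$$
m=\frac p{1+p^2},\qquad m'=\frac q{1+q^2},\qquad
D=(1+p^2)(1+q^2).
$$
Then $\ep x_1^2=m(2m+1)$ and $\ep x_2^2=m'(2m'+1)$, whence
\begin{equation}\label{eq:factor}
\ep\big(\ell(x)^2-\ep\Delta(x)^2\big)
=(m+m')(1+m+m')\big(1-4(m-m')^2\big).
\end{equation}
We have $\ep\,\ell(y)^2=p+q$ and $m+m'=(p+q)(1+pq)/D$. Since
$D-(1+pq)^2=(p-q)^2$, we also have
$$
(1+pq)(1+m+m')=(1+p)(1+q)\big(1+(p-q)^2r\big),
$$
where
$$
r=-\frac{p+q}{D(1+p)(1+q)} .
$$
The element $r$ is symmetric. It lies in the maximal ideal of
$F_2^-e(i,i)$, because $p$ and $q$ have the same residue and $k$
has characteristic $2$. By \eqref{eq:catalan}, the unit
\begin{equation}\label{eq:hminus}
h^-=\frac{1+p}{1+p^2}\,(1+2m-2m')\,\Gamma(p,q;r)
\end{equation}
satisfies \eqref{eq:h1}. Modulo $p-q$ it equals $(1+p)/(1+p^2)$.
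Hence $x_a\equiv h^-y_a$ for $a=1,2$, and \eqref{eq:h2} holds.
Being a series in $y_1^2$ and $y_2^2$, the element $h^-$ is even
and central.

Now let $z=1$. Then $P^+=\OO[[y_1-c_i^2,y_2-c_i^2]]$ is
commutative, and $\sigma$ exchanges $y_1$ and $y_2$. As $X$ is an
odd function, $U=(x_1+x_2)/(y_1+y_2)$ is an even symmetric element
of $P^+$. It is a unit, since it equals $(1+y_1^2)/(1+y_1^4)$ on
the diagonal $y_1=y_2$. The two conditions now read
$$
h\,\sigma(h)=N:=U^2\big(1-(x_1-x_2)^2\big),\qquad
h\equiv U \pmod{y_1-y_2}.
$$
Let $h_0\in P^+$ be the series \eqref{eq:hminus} with $p=y_1^2$
and $q=y_2^2$. It is even, it agrees with $U$ on the diagonal, and
$h_0\equiv h^-\bmod 2$. Since $\OO$ is torsion free, a symmetric
series which vanishes on the diagonal is divisible by
$(y_1-y_2)^2$. Therefore
$$
\frac{N}{h_0\,\sigma(h_0)}=1+(y_1-y_2)^2r'
$$
with $r'$ even and symmetric. Reducing \eqref{eq:h1} for $h^-$
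modulo $2$ shows that $h_0\sigma(h_0)=N$ in the domain
$\overline P$. Thus $r'\in 2P^+$. By \eqref{eq:catalan}, the even
unit
$$
h^+=h_0\,\Gamma(y_1,y_2;r')
$$
satisfies both conditions, and $h^+\equiv h^-\bmod2$.

By \eqref{eq:glue}, the pair $h=(h^+,h^-)$ is an even central unit
of $P$ which satisfies \eqref{eq:h1}. It satisfies \eqref{eq:h2}
by Lemma~\ref{lem:div}.
\end{proof}

\section{The quiver Hecke presentation}
\label{sec:iso}

\subsection{The algebra $R_n$}
We now regard $P_n$ as obtained from the central ring
\eqref{eq:Fy} by adjoining $y_1,\ldots,y_n$ with $y_ay_b=zy_by_a$
for $a\neq b$. If $i_a\ne i_b$, then
$$
Q(y_a,y_b)=\ep-
\frac{X(y_a)^2+X(y_b)^2+(1+z)X(y_a)X(y_b)}
{\big(X(y_a)^2-X(y_b)^2\big)^2}
$$
defines a central element of $P_ne(\bi)$, symmetric in $a$ and $b$.

Let $\widehat R_n$ be the algebra over $F_n^{S_n}$ generated by
$P_n$ and odd elements $\tau_1,\ldots,\tau_{n-1}$, subject to
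\begin{gather}
\tau_ae(\bi)=e(s_a\bi)\tau_a,\qquad
\tau_ay_b=zy_b\tau_a\quad(b\ne a,a+1),\label{R1}\\
y_{a+1}\tau_a-z\tau_ay_a=E_{a,a+1}=\tau_ay_{a+1}-zy_a\tau_a,
\label{R2}\\
\tau_a\tau_b=z\tau_b\tau_a\quad(|a-b|>1),\label{R3}\\
\tau_a^2e(\bi)=
\begin{cases}0&\text{if } i_a=i_{a+1},\\
Q(y_a,y_{a+1})e(\bi)&\text{if } i_a\ne i_{a+1},\end{cases}
\label{R4}
\end{gather}
and the following braid relation. The element
$(\tau_a\tau_{a+1}\tau_a-\tau_{a+1}\tau_a\tau_{a+1})e(\bi)$ is zero
unless $i_a=i_{a+2}\ne i_{a+1}$, and in that case it equals
\begin{equation}\label{R5}
(y_a+zy_{a+2})\,
\frac{Q(y_a,y_{a+1})-Q(y_{a+2},y_{a+1})}{y_{a+2}^2-y_a^2}\,e(\bi).
\end{equation}
This expression lies in $P_n$ by Lemma~\ref{lem:div}. Indeed, at
$z=1$ it is an ordinary divided difference, and at $z=-1$ the
series $Q$ involves only the squares of its arguments.

We put $R_n=\widehat R_n/(y_1)$. Since $y_1$ is invertible in
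$P_ne(\bi)$ when $i_1=1$, this imposes the usual level one
cyclotomic relations
\begin{equation}\label{R6}
y_1e(\bi)=0\quad(i_1=0),\qquad e(\bi)=0\quad(i_1=1).
\end{equation}

\begin{remark}
At $z=1$ the relations have the form of those of a quiver Hecke
algebra \cite{KL, Ro2}. At $z=-1$ they have the form of those of a
quiver Hecke superalgebra \cite{KKT} with two odd vertices. In the
latter case \eqref{eq:factor} shows that $Q(u,v)$ is a unit times
$$
1+\frac{\ep u^2}{1+u^4}+\frac{\ep v^2}{1+v^4}.
$$
Modulo $\mm$, the series $Q(u,v)$ is a unit times
$(1+X(u)+X(v))^2$. In the local coordinates $x_a-i_a$ this is the
standard polynomial of type $A_1^{(1)}$.
\end{remark}

\subsection{The isomorphism theorem}
For $a\ne b$ define a central unit $g_{ab}\in P_n$ as follows. Its
component at $\bi$ is $1$ if $i_a\ne i_b$. If $i_a=i_b=i$, it is
the element $g$ of Proposition~\ref{prop:g} with $y_a,y_b$ in place
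of $y_1,y_2$. Since $g$ is even, we have
$\sigma_c(g_{ab})=g_{s_c(a),s_c(b)}$.

\begin{theorem}\label{th:iso}
The identity map of $P_n$ and the assignment
\begin{equation}\label{eq:tau}
\tau_a\longmapsto g_{a,a+1}\,\phi_a+E_{a,a+1}\,\beta_{a,a+1}(y)
\end{equation}
define an isomorphism $\widehat R_n\cong\widehat H_n$. It induces
an isomorphism of $\Z/2$-graded $\Lambda$-algebras
$$
R_n\cong\OO\tS_n ,
$$
compatible with the inclusions $\tS_n\subset\tS_{n+1}$.
\end{theorem}

\begin{proof}
Denote the right side of \eqref{eq:tau} by $\tau_a$ as well. We
have
\begin{equation}\label{eq:lead}
\tau_a=g_{a,a+1}\,t_a+b_a,\qquad
b_a=E_{a,a+1}\beta_{a,a+1}(y)-g_{a,a+1}\beta_{a,a+1}(x).
\end{equation}
The odd element $b_a$ lies in $P_n$. On the components with
$i_a=i_{a+1}$ this follows from \eqref{eq:g}, and on the others the
denominators are units. Thus $\tau_a$ is an odd element of
$\widehat H_n$ which involves only the positions $a$ and $a+1$.
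This gives \eqref{R3}.

The element $\Psi_a=g_{a,a+1}\phi_a$ is an $a$-intertwiner.
Together with \eqref{eq:beta} this gives \eqref{R1} and
\eqref{R2}. By Lemma~\ref{lem:braid} and \eqref{eq:phi},
$$
\tau_a^2=g_{a,a+1}\,g_{a+1,a}\big(\ep-\beta_{a,a+1}(x)^2\big)
+E_{a,a+1}\beta_{a,a+1}(y)^2 .
$$
So \eqref{R4} follows from \eqref{eq:g} and the definition of $Q$.
Next, both $\Psi_a\Psi_{a+1}\Psi_a$ and
$\Psi_{a+1}\Psi_a\Psi_{a+1}$ are equal to
$$
g_{a,a+1}\,g_{a,a+2}\,g_{a+1,a+2}\;\phi_a\phi_{a+1}\phi_a .
$$
Hence Lemma~\ref{lem:braid} gives
$$
\tau_a\tau_{a+1}\tau_a-\tau_{a+1}\tau_a\tau_{a+1}
=zE_{a,a+2}\,\beta_{a,a+2}(y)\,(\tau_a^2-\tau_{a+1}^2).
$$
In view of \eqref{R4}, this is the braid relation \eqref{R5}. We
have constructed a homomorphism $\widehat R_n\to\widehat H_n$.

Choose a reduced word for each $w\in S_n$, and let $\tau_w$ be the
corresponding product. The algebra $P_n$ is generated over
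$F_n^{S_n}$ by the $e(\bi)$ and the $y_a$. So \eqref{R1} and
\eqref{R2} allow us to move elements of $P_n$ to the left of any
word in the $\tau_a$, modulo shorter words. By the remaining
relations, again modulo shorter words, a non-reduced word is zero
and two reduced words for $w$ agree up to a power of $z$. Therefore
$\widehat R_n=\sum_wP_n\tau_w$.

By \eqref{eq:lead}, the image of $\tau_w$ is a unit of $P_n$ times
$t_w$, plus a $P_n$-linear combination of elements $t_v$ of smaller
length. These images form a basis of $\widehat H_n$ over $P_n$, so
the homomorphism is bijective. The ideals $(y_1)$ and $(x_1)$
coincide, and \eqref{eq:cyc} gives $R_n\cong A_n$. The last
assertion holds because the formulas for $y_a$ and $\tau_a$ do not
depend on $n$.
\end{proof}

The theorem remains true after any base change. For instance, it
gives a presentation of the group algebra of $\tS_n$ over every
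field containing $\F_4$.

\begin{example}
Let $\ep=1$, and consider the block $\OO S_3^-e(0,1,1)$. There
$t_1t_2+t_2t_1=-1$, $M_2=t_1$ and $M_3=t_1+2t_2$. Thus $M_2^2=1$
and $M_3^2=3$. As $\rho(\omega)=1$ and $\rho(-\omega)=3$, we get
$$
y_2=\omega^2M_2,\qquad y_3=\frac{\omega}{\omega-1}M_3,\qquad
\tau_2=\frac{t_2-\omega^2t_1}{1-\omega}.
$$
The relation $\tau_2^2=0$ is the equation $1+\omega+\omega^2=0$.
\end{example}

\section{The derived equivalences between blocks}
\label{sec:derived}

Let $B$ and $B'$ be blocks of finite groups over $\OO$ or $k$. Let
$\Theta$ be a bounded complex of finitely generated
$(B',B)$-bimodules which are projective on each side, and put
$\Theta^\vee=\Hom_{B'}(\Theta,B')$. It is a {\em Rickard complex}
if the maps
\begin{equation}\label{eq:adj}
B\longrightarrow\Theta^\vee\otimes_{B'}\Theta,\qquad
\Theta\otimes_B\Theta^\vee\longrightarrow B'
\end{equation}
are homotopy equivalences of complexes of bimodules. It then
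induces a derived equivalence. We call it {\em splendid} if its
terms are direct summands of permutation bimodules. Both properties
are preserved by duals and tensor products.

\subsection{The complex attached to a reflection}
Fix $i\in I$ and a block $B=B_\alpha$ of $A_n$ with
$\la:=\la_i(\alpha)>0$. Let $B'=B_{\alpha'}$ be its image under the
$i$th reflection. It is a block of $A_{n'}$, where $n'=n+\la$.

For $j\le N$ let $e_{j,N}\in A_N$ be the sum of the $e(\bi)$ with
$i_{j+1}=\cdots=i_N=i$. Put $\partial_{j,N}=\tau_{w_0}e_{j,N}$,
where $w_0$ is the longest permutation of $\{j+1,\ldots,N\}$. By
Theorem~\ref{th:iso}, the elements $\tau_ae_{j,N}$ with $a>j$ have
square zero and satisfy the braid relations up to powers of $z$.
So $\partial_{j,N}$ is independent of the reduced word up to a
power of $z$.

\begin{lemma}\label{lem:idem}
There are even idempotents $f,f'\in A_N$ which commute with $A_j$
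and satisfy $A_N\partial_{j,N}=A_Nf$ and
$\partial_{j,N}A_N=f'A_N$.
\end{lemma}

\begin{proof}
Write $\partial=\partial_{j,N}$ and
$y^\delta=y_{j+1}^{N-j-1}\cdots y_{N-2}^2y_{N-1}$. Using \eqref{R1}
and \eqref{R2}, write $\partial y^\delta=\sum_vp_v\tau_ve_{j,N}$,
where $v$ runs over the permutations of $\{j+1,\ldots,N\}$ and the
$p_v$ are polynomials in the $y_a$. By degree, $p_1\in\Lambda$.
Modulo $\mm$ it is the longest divided difference of $y^\delta$,
which is $1$. So $p_1$ is a unit. As $\tau_v\partial=0$ for
$v\ne1$, we obtain $\partial y^\delta\partial=p_1\partial$. Take
$f=p_1^{-1}y^\delta\partial$ and $f'=p_1^{-1}\partial y^\delta$.
These elements are even and involve only positions larger than
$j$. Hence they commute with $A_j$.
\end{proof}

For $0\le j\le n$ define a $\Z/2$-graded $(B',B)$-bimodule
$$
\Theta^{j-n}=e_{\alpha'}A_{n'}\partial_{j,n'}\otimes_{A_j}
\partial_{j,n}A_ne_\alpha .
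$$
By Lemma~\ref{lem:idem} it is a direct summand of the permutation
bimodule $A_{n'}\otimes_{A_j}A_n$. The element $\partial_{j,N}$ is
both a left and a right multiple of $\partial_{j+1,N}$. So the
natural map $A_{n'}\otimes_{A_j}A_n\to A_{n'}\otimes_{A_{j+1}}A_n$
restricts to an even map
$d\colon\Theta^{j-n}\to\Theta^{j+1-n}$.

Let $j+2\le n$ and $\theta=\tau_{j+1}e_{j,j+2}\in A_{j+2}$. Every
element of $\Theta^{j-n}$ is a sum of tensors
$a\theta\otimes\theta b$. These vanish in
$A_{n'}\otimes_{A_{j+2}}A_n$, because $\theta^2=0$. Thus $d^2=0$,
and $\Theta$ is a complex.

\begin{lemma}\label{lem:CR}
The reduction $\overline\Theta$ is a Rickard complex for the blocks
$\overline{B}$ and $\overline{B'}$ of symmetric groups.
\end{lemma}

\begin{proof}
We recall the result of Chuang and Rouquier that we need. Let
$(\mathsf E,\mathsf F)$ be a weak $\mathfrak{sl}_2$-categorification
on a category $\mathcal A$. It is an
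$\mathfrak{sl}_2$-categorification if we are given endomorphisms
$\mathsf X$ of $\mathsf E$ and $\mathsf T$ of $\mathsf E^2$ which
satisfy the degenerate affine Hecke relations, with $\mathsf X$
minus a scalar locally nilpotent \cite[\S5.2]{CR}. In
characteristic $2$, let $\mathsf E^{(r)}\subset\mathsf E^r$ and
$\mathsf F^{(r)}\subset\mathsf F^r$ be the images of
$\sum_{w\in S_r}\mathsf T_w$. Consider the complex with terms
$\mathsf E^{(\la+r)}\mathsf F^{(r)}$ whose differential is the
restriction of the counit $\mathsf{EF}\to1$. By
\cite[\S6.1 and Theorem~6.4]{CR}, it induces an equivalence
$K^b(\mathcal A_{-\la})\to K^b(\mathcal A_\la)$ of bounded homotopy
categories.

Let $\mathsf E$ and $\mathsf F$ be $i$-induction and
$i$-restriction on $\bigoplus_NkS_N\text{-mod}$. They form a weak
categorification \cite[\S7.1]{CR}, and the counit is given by
multiplication. Modulo $\mm$, our elements $y_a$ and $\tau_a$ act
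on $\mathsf E^r$ by right multiplication and satisfy the ordinary
nilHecke relations. Let $\mathsf X$ be given by $y_a$, and let
$\mathsf T$ be given by
$$
\mathsf T_a=1+(1+y_a+y_{a+1})\tau_a .
$$
In the faithful polynomial representation of the nilHecke algebra,
$\mathsf T_a$ is the sum of the transposition $s_a$ and the divided
difference. Hence the degenerate affine Hecke relations hold.
Moreover $\mathsf X-c_i^2$ is locally nilpotent.

In the nilHecke algebra of rank $r$ over $k$ we have
$$
\sum_{w\in S_r}\mathsf T_w=\tau_{w_0}\prod_{a<b}(1+y_a+y_b).
$$
Indeed, the left side is annihilated on the left by each
$1+\mathsf T_a$, hence by each $\tau_a$. So it equals $\tau_{w_0}$
times a polynomial, which is read off from the leading term of
$\mathsf T_{w_0}$. The product is central, and it acts invertibly
on $\mathsf E^r$ and $\mathsf F^r$. Thus $\mathsf E^{(r)}$ and
$\mathsf F^{(r)}$ are the images of $\tau_{w_0}$. By
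Lemma~\ref{lem:idem}, forming these images commutes with reduction
modulo $\mm$. Therefore $\overline\Theta$ is the complex of Chuang
and Rouquier.

The same data define categorifications on the categories of
$(kS_N,\overline B)$-bimodules and of
$(kS_N,\overline{B'})$-bimodules. Apply the theorem to them, and
evaluate the unit on $\overline B$ and the counit on
$\overline{B'}$. This shows that the maps \eqref{eq:adj} for
$\overline\Theta$ are homotopy equivalences.
\end{proof}

\subsection{A lifting lemma}
The next lemma is a form of a lifting principle of Rouquier
\cite[Appendix]{Ro1}. We include a proof.

\begin{lemma}\label{lem:lift}
Let $G$ be a finite group with a central involution $z$. Let $Y$ be
a bounded complex of direct summands of permutation modules
$\OO\Omega$, where the $\Omega$ are finite $G$-sets on which $z$
acts freely. If $\overline Y$ is contractible, then so is $Y$.
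\end{lemma}

\begin{proof}
Homomorphisms between summands of permutation modules lift from $k$
to $\OO$. So it is enough to show that $Y'=Y/2Y$ is contractible.
For a $2$-subgroup $L$ of $G$, write $M(L)$ for the Brauer quotient
of a $kG$-module $M$. Recall that $(k\Omega)(L)=k[\Omega^L]$. By a
theorem of Bouc \cite{Bo} (see also \cite{BG}), a bounded complex
of summands of permutation $kG$-modules is contractible if all its
Brauer quotients are acyclic.

If $z\in L$, then $Y'(L)=0$. Suppose $z\notin L$, and let
$\overline L$ be the image of $L$ in $G/\langle z\rangle$. There is
a natural map
$$
\bigoplus_{L'}M(L')/(z-1)M(L')\longrightarrow
\overline M(\overline L),
$$
where $L'$ runs over the complements of $\langle z\rangle$ in
$L\times\langle z\rangle$. It is bijective for $M=k\Omega$, since
an $L$-stable orbit of $\langle z\rangle$ in $\Omega$ is fixed
pointwise by exactly one $L'$. Hence it is bijective for the terms
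of $Y'$. It follows that $Y'(L)/(z-1)Y'(L)$ is a summand of the
acyclic complex $\overline Y(\overline L)$. The terms of $Y'(L)$
are free over $k\langle z\rangle$, so $Y'(L)$ is an extension of
two copies of that summand. Thus it is acyclic.
\end{proof}

\subsection{The classification of the blocks}
Recall that the value of $\ep$ is fixed.

\begin{theorem}\label{th:derived}
Let $B$ be a block of $\OO\tS_n$ and $B'$ a block of
$\OO\tS_{n'}$. The following are equivalent:
\begin{enumerate}
\item $B$ and $B'$ have the same weight;
\item there is a splendid Rickard complex of $\Z/2$-graded
$(B',B)$-bimodules, with even differential, on which the left and
right actions of $z$ agree;
\item $B$ and $B'$ are derived equivalent as $\OO$-algebras.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1). By Section~\ref{sec:blocks} we may suppose that $B$ and
$B'$ are related by one reflection, so that $\Theta$ is defined.
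Let $Y$ be the cone of the first map in \eqref{eq:adj}. Its terms
are sums of summands of $A_n$ and of bimodules
$$
A_n\otimes_{A_j}A_{n'}\otimes_{A_{j'}}A_n .
$$
These are permutation modules for $\tS_n\times\tS_n$ on sets where
$(z,1)$ acts freely. The terms of $\Theta$ are projective over
$B'$, so $\overline Y$ is the corresponding cone for
$\overline\Theta$. It is contractible by Lemma~\ref{lem:CR}. By
Lemma~\ref{lem:lift}, $Y$ is contractible. The same argument
applies to the second map in \eqref{eq:adj}. This proves (2), and
(2) implies (3).

A derived equivalence preserves the elementary divisors of the
Cartan matrix. The largest of them is the order of a defect group.
For a block of weight $w$ this is twice the $2$-part of $(2w)!$,
which determines $w$. So (3) implies (1).
\end{proof}

\begin{corollary}\label{cor:descend}
Let $B$ and $B'$ have the same weight $w$.
\begin{enumerate}
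\item The spin blocks $B^-$ and $B'^-$ are derived equivalent, and
their even centers are isomorphic.
\item If $w>0$, then the blocks of the double covers of the
alternating groups covered by $B$ and $B'$ are splendidly Rickard
equivalent. So are the corresponding blocks of the alternating
groups.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\Theta$ be as in Theorem~\ref{th:derived}(2). Homotopy
equivalences survive the specializations $z=\pm1$. The centers of
$B^-$ and $B'^-$ both map isomorphically onto the endomorphism ring
of $\Theta^-$ in the homotopy category, and these maps preserve
parity. This proves (1).

For $w>0$ a defect group of $B$ contains odd elements. So the even
part $B_{\bar0}$ is a single block, and $B$ contains an odd unit.
The same holds for $B'$. Hence the even parts of the maps
\eqref{eq:adj} are the corresponding maps for $\Theta_{\bar0}$. The
even component of a contracting homotopy is again a contracting
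homotopy. Thus $\Theta_{\bar0}$ is a Rickard complex, and it is
splendid. Setting $z=1$ gives the last statement.
\end{proof}

\begin{remark}\label{rem:omega}
Theorem~\ref{th:derived} fails over $\Z_2$. The blocks of weight
$1$ of $\tS_2$ and $\tS_5$ each contain two rational characters of
the symmetric group and one pair of associate spin characters.
These pairs are labeled by $(2)$ and $(3,2)$. For $\ep=z$, Schur's
formula \cite{Sch} shows that their values generate
$\Q(\sqrt{-1})$ and $\Q(\sqrt3)$. For $\ep=1$ the fields are $\Q$
and $\Q(\sqrt{-3})$. Since $-3$ is not a square in $\Q_2$, the
centers of the two blocks over $\Z_2$ are not isomorphic.
\end{remark}

\section{Connections with decomposition numbers}
\label{sec:dec}

\subsection{The graded family}
Let $\K$ be an algebraic closure of $\Q_2(\omega)$. Let $\RR_n$ be
the $\OO[\hbar]$-algebra generated by orthogonal idempotents
$e(\bi)$ with sum $1$, by anticommuting elements $y_a$ which
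commute with the $e(\bi)$, and by elements $\tau_a$. Its relations
are \eqref{R1}--\eqref{R6}, with $z=-1$ and
$$
Q(u,v)=u^2+v^2+\hbar .
$$
No completion is involved. The algebra is graded, with
$\deg y_a=2$ and $\deg\hbar=4$. The degree of $\tau_ae(\bi)$ is
$-2$ if $i_a=i_{a+1}$, and $2$ otherwise. Put
$$
\RR_n^0=\K\otimes_\OO\RR_n/(\hbar),\qquad
\RR_n^1=\K\otimes_\OO\RR_n/(\hbar-1).
$$
Thus $\RR_n^0$ is the graded level one cyclotomic quiver Hecke
superalgebra of type $A_1^{(1)}$ with two odd vertices. In
characteristic $0$ this type is known from the Hecke--Clifford
superalgebras at a primitive eighth root of unity \cite{Ts, KKT}.

\begin{theorem}\label{th:family}
The algebra $\RR_n$ is free of rank $n!$ over $\OO[\hbar]$. There
are isomorphisms
$$
\RR_n/(2,\hbar)\cong kS_n,\qquad \RR^1_n\cong\K S_n^-,
$$
which preserve the idempotents $e(\bi)$.
\end{theorem}

\begin{proof}
Modulo $(2,\hbar)$ the relations are those of the level one
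cyclotomic quiver Hecke algebra of type $A_1^{(1)}$ over $k$. So
the first isomorphism is the main theorem of \cite{BK1}.

We construct a surjection $\RR_n^1\to\K S_n^-$. Rescaling $t_a$ and
$x_a$ by $\pm\sqrt{-1}$ identifies the spin algebras for the two
values of $\ep$ and preserves the $e(\bi)$. So we take $\ep=1$. The
eigenvalues of the $M_a^2$ are then among the triangular numbers
$j(j+1)/2$ with $0\le j<n$ \cite{Naz, Ser}. The polynomial
$\mu(2\mu+1)$ maps $\Z$ bijectively onto the triangular numbers. It
preserves parity, and its derivative has no integer zero.

Repeat the construction of Section~\ref{sec:affine} for
$\K\otimes_\OO H_n^-$, completing now at the points
$x_a^2=\mu_a(2\mu_a+1)$ with $\mu\in\{-n,\ldots,n\}^n$. In the
resulting ring $F'_n$ we can write $x_a^2=m_a(2m_a+1)$, where $m_a$
has constant term $\mu_a$ on the component $\mu$. Let $e(\bi)$ be
the sum of the identities of the components with
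$\mu\equiv\bi\bmod2$. Its image in $\K S_n^-$ is the idempotent
defined earlier. Choose a square root of each odd integer, and put
$$
y_a=x_a(1+2m_a)^{-1/2},\qquad\text{so that } y_a^2=m_a .
$$
For $a\ne b$ write $m=m_a$ and $m'=m_b$, and define $g_{ab}$ on the
component $\mu$ by
$$
g_{ab}=\begin{cases}
\dfrac{\Delta_{ab}(x)}{\Delta_{ab}(y)}
\Big((1+m+m')\big(1-4(m-m')^2\big)\Big)^{-1/2}
&\text{if }\mu_a\equiv\mu_b,\\[3mm]
\Big(\dfrac{-\Delta_{ab}(x)^2}{(m+m')(1-4(m-m')^2)}\Big)^{1/2}
&\text{if }\mu_a\not\equiv\mu_b .
\end{cases}
$$
The radicands are units, symmetric in $m$ and $m'$. We choose the
constant terms of the roots to depend only on the set
$\{\mu_a,\mu_b\}$. If $\mu_a=\mu_b$, we use the chosen root of
$1+2\mu_a$.

In the first case \eqref{eq:h1} holds by \eqref{eq:factor}, and
\eqref{eq:h2} holds by the choice of the root. So \eqref{eq:g}
holds. In the second case \eqref{eq:factor} gives
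$$
g_{ab}\,g_{ba}\big(1-\beta_{ab}(x)^2\big)=1+y_a^2+y_b^2 .
$$
The verification of the relations in Theorem~\ref{th:iso} now
applies word for word to the elements \eqref{eq:tau}, with
$Q(u,v)=1+u^2+v^2$. Since $M_1=0$, we obtain a homomorphism
$\RR_n^1\to\K S_n^-$. Its image contains the $m_a$, hence the image
of $F_n'$, and hence the $M_a$. By \eqref{eq:lead} it contains the
$t_a$. So it is surjective.

As in the proof of Theorem~\ref{th:iso}, $\RR_n$ is spanned over
$\OO[\hbar]$ by the elements
$y_1^{r_1}\cdots y_n^{r_n}e(\bi)\tau_w$. Its degrees are therefore
bounded below, and each graded piece is finite over $\OO$. By the
first isomorphism and the graded Nakayama lemma, $\RR_n$ is
generated over $\OO[\hbar]$ by $n!$ homogeneous elements. The
surjection just constructed shows that they are linearly
independent in $\RR_n^1$, so it is an isomorphism. A nontrivial
homogeneous relation among them would stay nontrivial at $\hbar=1$.
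Hence they form a basis of $\RR_n$.
\end{proof}

\subsection{The adjustment matrix}
Let $\bar k$ be an algebraic closure of $k$. For a finite
dimensional module $M$ over $\K S_n^-$, $\RR_n^0$ or $\bar kS_n$,
put
$$
\ch M=\sum_{\bi\in I^n}\dim\big(e(\bi)M\big)\,\bi .
$$
Let $V$ be a simple $\K S_n^-$-module and $L$ a simple
$\RR_n^0$-module. By choosing lattices, and by
Theorem~\ref{th:family} in the case of $L$, we obtain
$\bar kS_n$-modules $\overline V$ and $\overline L$ with the same
characters as $V$ and $L$. The multiplicities $[\overline V:D]$ of
the simple modules $D$ are the $2$-modular spin decomposition
numbers.

Now put $\hbar=\eta^2$. Let a homogeneous element of $\RR_n$ of
degree $2j$ act on $V[\eta^{\pm1}]$ as $\eta^j$ times its image in
$\RR_n^1$. The $\K[\eta]\otimes_{\OO[\hbar]}\RR_n$-submodule
generated by $V$ is free over $\K[\eta]$ of rank $\dim V$. Its
fiber at $\eta=0$ is an $\RR_n^0$-module $V^0$ with
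$\ch V^0=\ch V$.

We need one standard branching property. Let $M$ be a simple module
over $\bar kS_n$ or $\RR^0_n$, and let $i\in I$. Let $r$ be maximal
such that a word of $\ch M$ ends in $i^r$. Then $e_{n-r,n}M$, as a
module over the algebra of rank $n-r$, has $r!$ composition
factors, all isomorphic to one simple module $M'$. Moreover $M$ is
determined by $i$, $r$ and $M'$. See \cite[\S5.1]{Kle} and
\cite[\S6]{HW}. The second reference deals with graded
supermodules. It applies here because every simple
$\RR_n^0$-module can be graded, and parity in $\RR_n^0$ is half the
degree modulo $2$.

\begin{theorem}\label{th:adjust}
The matrix $([\overline L:D])$, indexed by the simple
$\RR_n^0$-modules $L$ and the simple $\bar kS_n$-modules $D$, is
square, and it is unitriangular for suitable orderings. For every
simple $\K S_n^-$-module $V$ we have
$$
[\overline V:D]=\sum_L\,[V^0:L]\,[\overline L:D].
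$$
\end{theorem}

\begin{proof}
For a nonzero module $M$, let $\str(M)$ be the lexicographically
largest sequence $(r_1,r_2,\ldots)$ of nonnegative integers such
that the word
$$
\cdots1^{r_4}\,0^{r_3}\,1^{r_2}\,0^{r_1}
$$
occurs in $\ch M$. Suppose $M$ is simple over $\bar kS_n$ or
$\RR_n^0$, and apply the branching property repeatedly. We see that
this word has multiplicity $\prod_jr_j!$, and that $\str(M)$
determines $M$. In particular, the characters of the simple modules
of either algebra are linearly independent. The displayed formula
now follows from
$$
\ch\overline V=\ch V^0=\sum_L[V^0:L]\,\ch\overline L .
$$

Since $\ch\overline L=\ch L$, every composition factor $D$ of
$\overline L$ satisfies $\str(D)\le\str(L)$. Comparing the
multiplicities of the word attached to $\str(L)$, we see that
equality holds for exactly one factor $D_L$, which occurs once.
The map $L\mapsto D_L$ is injective, because $\str(L)$ determines
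$L$.

It remains to see that it is surjective. By Schur's theory
\cite{Sch}, the spin characters restricted to the elements of odd
order span a space whose dimension is the number of partitions of
$n$ into odd parts. This is also the number of modules $D$. So the
matrix $([\overline V:D])$ has full column rank. By the formula
already proved, there are at least as many modules $L$ as modules
$D$.
\end{proof}

\begin{example}
For the ordinary characters of $S_n$, James's adjustment matrix
\cite{Ja} comes from the Iwahori--Hecke algebra at $q=-1$. That
algebra cannot serve for the spin characters. For $n=5$, its simple
modules in the principal block have dimensions $1$ and $5$, and the
latter reduces to $D^{(3,2)}+D^{(5)}$. The basic spin module $V$
has dimension $4$ and reduces to $D^{(3,2)}$, which is not a
nonnegative combination of these two reductions. By contrast, $V^0$
is a simple $\RR_5^0$-module which lifts $D^{(3,2)}$.
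\end{example}

\begin{problem}
Determine the characters of the simple $\RR_n^0$-modules. By
Theorem~\ref{th:adjust}, they give upper bounds for the characters
of all simple $\bar kS_n$-modules, and lower bounds for all
$2$-modular spin decomposition numbers.
\end{problem}

\end{document}
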